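\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hq}{\mathbb H}
\newcommand{\U}{\mathcal U}
\newcommand{\sa}{\mathsf a}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\db}{\bar\partial}

\begin{document}

\begin{abstract}
We prove that every smooth quaternionic contact structure of dimension at least eleven, and every integrable one of dimension seven, is the conformal infinity of a quaternionic K\"ahler metric on a collar. This removes the hypothesis of real analyticity from theorems of Biquard and Duchemin. The metric is unique among those whose hyperk\"ahler cone extends smoothly to the boundary. We deduce that quaternionic contact structures of indefinite signature are always real analytic, and we show that definite ones need not be.
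\end{abstract}

\title{On the filling of smooth quaternionic contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

The real, complex and quaternionic hyperbolic spaces induce on their spheres at infinity a conformal, a CR and a quaternionic contact (qc) structure. Given a curved structure of one of these types, one may ask whether it is still the infinity of a special metric, at least on a collar. Real analytic data can be handled by complexification. For smooth data one faces a Cauchy problem for an overdetermined elliptic system, and the answer depends on the geometry and on the dimension.

The CR case shows how large the difference is. A real analytic CR manifold of hypersurface type always embeds in a complex manifold. For smooth strictly pseudoconvex structures even local embedding fails in dimension three, and in high dimensions it is a deep theorem of Kuranishi \cite{Ku}; see also \cite{W}. Catlin \cite{Ca} proved that three positive Levi eigenvalues suffice to construct a complex structure on one side. Similarly, every real analytic conformal three-manifold is the infinity of a self-dual Einstein metric on a collar \cite{L1}, while filling the ball requires a positive frequency condition \cite{B2}.

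For qc structures the basic result is due to Biquard \cite{B1}: a \emph{real analytic} qc manifold of dimension $4n+3\ge11$ is the conformal infinity of a quaternionic K\"ahler metric defined near the boundary. Duchemin \cite{D} found the integrability condition under which this holds in dimension seven. These theorems are sometimes quoted without the analyticity, but it is used to embed the twistor CR manifold, whose Levi form has signature $(2n+1,1)$, in a complex manifold. As far as we know, the only general existence theorem for non-analytic data is Biquard's theorem \cite{B2} on small deformations of the standard sphere.

In this paper we solve the problem for all smooth qc manifolds, with no compactness or smallness assumption. As in \cite{B1}, the metric lives on a collar; we do not construct a complete metric.

Our starting point is an idea of Minchev and Slov\'ak \cite{MS}. They solve the equivalence problem by passing at once to a small principal bundle $P\to M$ with structure algebra $\Hq$. There the geometry is carried by three tautological forms $\eta_1,\eta_2,\eta_3$ and is controlled by exterior differentiation. They prolong $P$ to obtain the Cartan connection, whereas we thicken it by one real dimension. Their structure equations show that $\alpha=\eta_2+i\eta_3$ satisfies
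\begin{equation}\label{main-eq}
(d\alpha)^{n+3}=0,
\end{equation}
and the filling problem becomes the problem of extending $\alpha$ to one side of $P$ so that this single equation persists. A formal solution is explicit. The error satisfies a Bianchi identity, which is just $d^2\alpha=0$, and this allows us to remove it by iteration.

The use of a Nash--Moser iteration on a thin one-sided neighborhood, and the threshold of three eigenvalues, come from Catlin's work \cite{Ca}; compare also \cite{Ha1}. His theorem gives a complex structure, but we also need a holomorphic contact form, a real structure and uniqueness. We therefore prove a general solvability theorem. It uses only interior estimates, with weights in the manner of H\"ormander \cite{Ho} and Andreotti--Vesentini \cite{AV}. The passage from $\alpha$ to the metric is the inverse twistor construction \cite{HKLR,L2} on the Swann bundle \cite{Sw}, which we carry out up to the boundary.

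The results are arranged as follows. Section \ref{prelim} defines fillings, and Proposition \ref{metric} describes their quaternionic K\"ahler metrics. The solvability theorem is Theorem \ref{cauchy}. The main result, the existence and uniqueness of fillings, is Theorem \ref{main}. Theorem \ref{analytic} shows that indefinite qc structures are real analytic. Definite ones retain a unique continuation property (Corollary \ref{ucp}), but they need not be analytic, and their fillings need not extend across the boundary (Proposition \ref{example}). The standard facts that we use are stated in the appendix.

\section{Preliminaries}\label{prelim}

\subsection{Conventions concerning quaternionic forms}

Smooth means $C^\infty$, up to the boundary if there is one. The index $s$ runs from $1$ to $3$, and $m=n+2$ with $n\ge1$. We write quaternions as $q=q_1+q_2j$ with $q_1,q_2\in\C$, and one-forms with values in $\im\Hq$ as
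$$\eta=i\eta_1+j\eta_2+k\eta_3=i\eta_1+\alpha j,\qquad \alpha=\eta_2+i\eta_3 .$$
The group $\Hq^*/\pm1\cong\R^+\times SO(3)$ acts on principal bundles from the left. We call $\eta$ \emph{equivariant} if $\lambda^*\eta=\lambda\eta\bar\lambda$ for all $\lambda\in\Hq^*$. An equivariant form is determined by $\alpha$, and it satisfies $j^*\alpha=\bar\alpha$ and $\lambda^*\alpha=\lambda^2\alpha$ for $\lambda\in\C^*$.

If $A$ is an $\im\Hq$-valued one-form and $f$ a real function on a manifold $X$, then
\begin{equation}\label{shape}
\eta=qA\bar q+f\im(dq\,\bar q)
\end{equation}
is equivariant on $(\Hq^*/\pm1)\times X$. This shape is preserved by changes of trivialization. Multiplying out gives
\begin{equation}\label{shape-alpha}
\alpha=\sum_s\zeta_sA_s+f\,(q_1dq_2-q_2dq_1),\qquad
\zeta=\big(-2iq_1q_2,\ q_1^2+q_2^2,\ i(q_1^2-q_2^2)\big).
\end{equation}
The map $\zeta$ identifies $\Hq^*/\pm1$ with the cone $\{\sum\zeta_s^2=0\}\subset\C^3\setminus0$. Left multiplication by $j$ becomes conjugation, and the right multiplications become the group $\R^+\times SO(3)$.

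A closed complex two-form on a manifold of real dimension $4m$ is \emph{complex symplectic} if it has rank $2m$ and its kernel is complementary to the conjugate of the kernel. The kernel is then the $(0,1)$-bundle of an integrable almost complex structure.

\subsection{Quaternionic contact manifolds}

A qc structure on a manifold $M$ of dimension $4n+3$ is a distribution $H$ which is locally the common kernel of three independent one-forms $\hat\eta_s$ such that
$$d\hat\eta_s=2\hat g(\hat I_s\cdot,\cdot)\quad\text{on }H .$$
Here $\hat g$ is a metric on $H$ of signature $(4p,4p')$, and the $\hat I_s$ satisfy the quaternion relations. The conformal class of $\hat g$ is determined by $H$ up to sign. We regard it as part of the structure and choose the sign so that $p\ge1$.

We also require Reeb fields, that is, vector fields $\hat\xi_s$ dual to the $\hat\eta_s$ with $d\hat\eta_s(\hat\xi_t,\cdot)+d\hat\eta_t(\hat\xi_s,\cdot)=0$ on $H$. They always exist if $n\ge2$, and for $n=1$ their existence is Duchemin's integrability condition; see \cite{B1,D,MS}.

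The triples $\hat\eta$ are the local sections of a principal $\Hq^*/\pm1$-bundle $P\to M$. Its tautological form $\eta$ is equivariant and equals $q\hat\eta\bar q$ in the trivialization given by $\hat\eta$. By \cite[Lemmas 3.1 and 3.2]{MS}, the $\eta_s$ can be completed locally to a coframe of $P$ by real forms $\varphi_0,\dots,\varphi_3$, complex forms $\theta^1,\dots,\theta^{2n}$ and the conjugates of the latter, so that
\begin{equation}\label{str}
\begin{aligned}
d\eta_1&=-\varphi_0\wedge\eta_1-\tfrac i2(\beta\wedge\bar\alpha+\alpha\wedge\bar\beta)+2i\,g_{a\bar b}\,\theta^a\wedge\bar\theta^{b},\\
d\alpha&=-(\varphi_0+i\varphi_1)\wedge\alpha+i\beta\wedge\eta_1+2\pi_{ab}\,\theta^a\wedge\theta^b .
\end{aligned}
\end{equation}
Here $\beta=\varphi_2+i\varphi_3$, the constant matrix $g_{a\bar b}$ is Hermitian of signature $(2p,2p')$, and $\pi_{ab}$ is constant, skew and nondegenerate.

Let $Y=P/\C^*$. This is a bundle of spheres $Y_x$ over $M$, on which $j$ acts antipodally. The next lemma recovers Biquard's twistor CR structure on $Y$.

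\begin{lemma}\label{CR}
The form $d\alpha$ has rank $2m$ on $P$. Its kernel $K$ contains $\partial/\partial\bar q_1$ and $\partial/\partial\bar q_2$, and $K\oplus\bar K=\C\otimes\ker\eta_1$. The Hermitian form $-i\,d\eta_1(Z,\bar Z)$ on $\bar K$ has $2p+1$ positive and $2p'+1$ negative eigenvalues, and its null space is tangent to the $\C^*$-orbits.
\end{lemma}

\begin{proof}
By \eqref{str}, $K$ is the common kernel of the $2m$ independent forms $\varphi_0+i\varphi_1,\alpha,\beta,\eta_1,\theta^a$. This gives the rank and the direct sum. The assertion about $\partial/\partial\bar q_1,\partial/\partial\bar q_2$ follows from \eqref{shape-alpha} with $f=0$. The first line of \eqref{str} gives the signature and shows that the null space is a line. Finally, $\eta_1$ vanishes on the $\C^*$-orbits and $\lambda^*\eta_1=|\lambda|^2\eta_1$ for $\lambda\in\C^*$, so these orbits are null.
\end{proof}

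\subsection{Fillings}

\begin{lemma}\label{HK}
Let $\dim X=4n+4$, let $\eta$ be as in \eqref{shape}, and suppose that $d\alpha$ is complex symplectic. Then $d\eta_s=G(I_s\cdot,\cdot)$ for a pseudo-hyperk\"ahler structure $(G,I_s)$. If $V_0,\dots,V_3$ are the vector fields generated by $1,i,j,k$ and $\mu=f|q|^2$, then
\begin{equation}\label{vertical}
V_s=I_sV_0,\qquad G(V_0,\cdot)=d\mu,\qquad G(V_s,\cdot)=2\eta_s,\qquad G(V_0,V_0)=2\mu .
\end{equation}
\end{lemma}

\begin{proof}
View $\omega_s=d\eta_s$ as maps from vectors to covectors. By equivariance, $\omega_2+i\omega_3$ and its cyclic permutations are complex symplectic. So the $\omega_s$ are invertible, and the three resulting complex structures satisfy $\omega_2I_1=-\omega_3$ and $\omega_3I_1=\omega_2$, together with the cyclic permutations of these relations. Hence $\omega_2I_1I_2I_3=-\omega_2$, which gives the quaternion relations.

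Put $G=-\omega_1I_1=\omega_1\omega_2^{-1}\omega_3$. Then $GI_s=\omega_s$, and the transpose of $G$ is $-\omega_3\omega_2^{-1}\omega_1=-\omega_3I_3=G$. The structure is hyperk\"ahler by Hitchin's lemma (see \ref{app-geom}).

By \eqref{shape-alpha}, the fields $\partial/\partial\bar q_1,\partial/\partial\bar q_2$ lie in $\ker d\alpha$. Thus $V_1=I_1V_0$, and $V_s=I_sV_0$ by equivariance. Since $\eta(V_0)=0$ and $\eta_1(V_1)=\mu$, Cartan's formula gives $V_0\lrcorner\,\omega_s=2\eta_s$ and $V_1\lrcorner\,\omega_1=-d\mu$. This proves \eqref{vertical}.
\end{proof}

A \emph{filling} of $(M,H)$ consists of a manifold $X$ with boundary $M$, a principal $\Hq^*/\pm1$-bundle $\U\to X$ with $\U|_M=P$, and a smooth form $\eta$ on $\U$ whose pull-back to $P$ is the tautological form, such that:
\begin{enumerate}
\item locally $\eta$ has the shape \eqref{shape}, where $\rho=-f$ is a defining function of $M$, positive in the interior;
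\item $d\alpha$ is complex symplectic, including at the boundary.
\end{enumerate}
Only the germ along $M$ matters, so we may assume $X\cong M\times[0,1)$. A \emph{two-sided filling} is defined in the same way, except that $M$ is an interior hypersurface of $X$ across which $\rho$ changes sign.

\begin{prop}\label{metric}
The interior of a filling carries a quaternionic K\"ahler metric $g$ of signature $(4p+4,4p')$ with conformal infinity $H$. More precisely, near each point of $M$,
\begin{equation}\label{asympt}
g=\frac{d\rho^2}{4\rho^2}+\frac{A_1^2+A_2^2+A_3^2}{\rho^2}+\frac h\rho ,
\end{equation}
where $A$ and $h$ are smooth up to $M$, $A|_{TM}=\hat\eta$ and $h|_H=\hat g$.
\end{prop}

\begin{proof}
Let $\mathcal V$ be the span of $V_0,\dots,V_3$. By \eqref{vertical}, $\mathcal V^\perp=\ker d\mu\cap\ker\eta$. Along $P$ the space $\mathcal V$ is null and $\mathcal V^\perp/\mathcal V\cong H$. On this quotient, at $q=1$, the forms $d\eta_s$ are the fundamental forms both of $(G,I_s)$ and of $(2\hat g,\hat I_s)$. The three forms determine the metric, so $G$ induces $2\hat g$. Thus $G$ has signature $(4p+4,4p'+4)$.

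In the interior $\mathcal V$ is negative definite. The invariant tensor
$$g=-\frac G{2\mu}+\frac{d\mu^2+4\sum\eta_s^2}{4\mu^2}$$
has kernel $\mathcal V$ and descends to a metric of signature $(4p+4,4p')$. Setting $q=1$ gives \eqref{asympt}, with $h$ the pull-back of $G/2$.

On the $SO(3)$-bundle $\{\mu=-1\}$ the form $-\eta$ is a principal connection with horizontal space $\mathcal V^\perp$. Up to a constant factor, the components of its curvature in a local section are the fundamental forms of an almost hyper-Hermitian structure with metric $g$. Choose the section horizontal at a given point. The three forms are then closed at that point by the Bianchi identity, and parallel there by Hitchin's lemma. So their span is preserved by the Levi-Civita connection.
\end{proof}

\section{The Bianchi identity and a Cauchy problem}\label{analysis}

\subsection{Dolbeault systems}

In this section $Y$ is any odd-dimensional manifold with a family of complete metrics $\gamma_\varepsilon$, where $\varepsilon>0$ is small. We put $W=Y\times[-2,2]$, with the metric $\gamma_\varepsilon+d\tau^2$. We assume that the $\gamma_\varepsilon$ have bounded geometry uniformly in $\varepsilon$, and we use the word \emph{bounded} in the sense of \ref{app-bg}. No constant below depends on $\varepsilon$.

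We write $\|\cdot\|_{k,a}$ for the Sobolev $H^k$-norm on $Y\times(0,a)$, and $\|\cdot\|_k=\|\cdot\|_{k,1}$. Fix $d'\ge1$ with $H^{d'}\subset C^1$. Fix also a much larger integer $d$, depending only on the dimension, and a small constant $c_0>0$. A smooth section $\phi$ is \emph{admissible} if it vanishes for $\tau\le0$, all its norms $\|\phi\|_k$ are finite, and $\|\phi\|_d<c_0$.

For an almost complex structure on $W$, the form $(Z,Z')\mapsto(d\db\tau)(Z,\bar Z')$ on $T^{1,0}W$ is Hermitian. Its restriction to $\ker\partial\tau$ is the \emph{Levi form} of $\tau$.

Let $\phi\mapsto F(\phi)$ be a bounded nonlinear first order operator between bounded real vector bundles, defined for small $1$-jets. Let $L_\phi$ be its linearization at $\phi$. Let $B_\phi$ be a linear first order operator from the target of $F$ to a third bounded bundle, whose coefficients are bounded functions of the $2$-jet of $\phi$. We call these data a \emph{Dolbeault system of degree} $l\ge1$ if the following conditions hold.
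\begin{enumerate}
\item[(D1)] There are an almost complex structure $J_\phi$ and identifications of the three bundles with
$$\Lambda^{0,l-1}\otimes E,\qquad\Lambda^{0,l}\otimes E,\qquad\Lambda^{0,l+1}\otimes E,$$
under which $L_\phi$ and $B_\phi$ have the principal symbol of $\db$. Here $E$ is a bounded Hermitian bundle. The structure $J_\phi$, the identifications and their inverses are bounded functions of the $1$-jet of $\phi$.
\item[(D2)] The Bianchi identity $B_\phi F(\phi)=0$ holds on $\{0<\tau<1\}$ for all admissible $\phi$.
\item[(D3)] For $\phi=0$, the Levi form of $\tau$ has everywhere at least $l+1$ eigenvalues $\le-2c_1$, with $c_1>0$ constant.
\item[(D4)] $F(0)$ vanishes to infinite order at $\tau=0$, and $\|F(0)\|_k\le C_k\varepsilon$ for every $k$.
\end{enumerate}
We take $c_0$ so small that, for admissible $\phi$, the Levi form for $J_\phi$ has $l+1$ eigenvalues $\le-c_1$. None of the $J_\phi$ is assumed integrable.

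\subsection{The linear estimates}

Fix an admissible $\phi$ and drop it from the notation. We use the Hermitian metric obtained by averaging the metric of $W$ over $J$ and adding $\kappa|\partial\tau|^2$, with a large constant $\kappa$ chosen in the next proof. For a function $\chi(\tau)$, let $(\cdot,\cdot)_\chi$ be the $L^2$-product with weight $e^{-\chi}$. Formal adjoints refer to its real part.

\begin{lemma}\label{carleman}
There are constants $\lambda_0$ and $C$ with the following property. Let $\chi$ be smooth on an open interval $I\subset(0,1)$, with $\chi'\ge\lambda_0$, with $\chi''\le0$ where $\tau\le\frac14$, and with $\chi''\ge0$ where $\tau\ge\frac18$. Then
$$\|\sqrt{\chi'}\,u\|_\chi\le C\big(\|Bu\|_\chi+\|L^*u\|_\chi\big)$$
for every $E$-valued $(0,l)$-form $u$ with compact support in $Y\times I$.
\end{lemma}

\begin{proof}
Bounded terms of order zero can be absorbed by increasing $\lambda_0$. So we may use a bounded partition of unity, work in one chart, and keep only the principal parts. Take a unitary frame of $E$ and a unitary frame $e_0,e_1,\dots$ of $T^{1,0}W$ with $e_a\tau=0$ for $a\ge1$. Put $\delta_a=e_a-e_a\chi$. Up to a bounded function independent of $\chi$, the adjoint of $\bar e_a$ is $-\delta_a$. Moreover,
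$$[\delta_a,\bar e_b]=\chi_{a\bar b}+\sum_c\big(x_{ab}^c\,\delta_c+y_{ab}^c\,\bar e_c\big),\qquad \chi_{a\bar b}=(d\db\chi)(e_a,\bar e_b),$$
where $x_{ab}^c,y_{ab}^c$ are the components of $[e_a,\bar e_b]$.

Let $v,v'$ stand for components of $u$. Call an \emph{error} any sum of terms $(x\delta_av,v')_\chi$, $(x\bar e_av,v')_\chi$, $(xv,v')_\chi$ and their conjugates, where $x$ is bounded in $C^1$ independently of $\chi$. For such $x$, two integrations by parts give
\begin{equation}\label{parts}
(x\delta_av,\delta_bv')_\chi-(x\bar e_bv,\bar e_av')_\chi=(x\chi_{a\bar b}v,v')_\chi+\text{error}.
\end{equation}
Let $Q$ be the sum of the squared norms of $\sum\bar e^a\wedge\bar e_au$ and $\sum\bar e_a\lrcorner\,\delta_au$, the principal parts of $Bu$ and $-L^*u$. With $u_a=\bar e_a\lrcorner\,u$, expansion and \eqref{parts} yield
$$Q=\sum_a\|\bar e_au\|_\chi^2+\sum_{a,b}(\chi_{a\bar b}u_a,u_b)_\chi+\text{error}.$$

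Let $\Theta$ be a Hermitian matrix function, bounded in $C^1$, with $0\le\Theta\le1$. Split the first sum according to $1=(1-\Theta)+\Theta$, and apply \eqref{parts} to the second part. We obtain
$$Q=\sum_{a,b}\big((1-\Theta)_{ba}\bar e_bu,\bar e_au\big)_\chi+\sum_{a,b}(\Theta_{ba}\delta_au,\delta_bu)_\chi+\int\mathcal R\,e^{-\chi}+\text{error},$$
where
$$\mathcal R=\sum_{a,b}\chi_{a\bar b}\big(\langle u_a,u_b\rangle-\Theta_{ba}|u|^2\big).$$
The first two sums are nonnegative. In an error, integration by parts exchanges $\bar e_a$ and $\delta_a$. We can therefore split each error in the same way, writing its $(1-\Theta)$-part with the $\bar e_a$ and its $\Theta$-part with the $\delta_a$. The Cauchy--Schwarz inequality then gives
$$Q\ge\int\mathcal R\,e^{-\chi}-C\|u\|_\chi^2 .$$

It remains to choose $\Theta$. We have $\chi_{a\bar b}=\chi'\tau_{a\bar b}+\chi''(e_a\tau)(\bar e_b\tau)$. Let $c_2>0$ be small. Choose $\kappa$ so that $|\tau_{0\bar b}|\le c_2$ for all $b$; this does not change the Levi form. Take $\Theta$ block diagonal. Its entry $\Theta_{00}(\tau)$ equals $1$ for $\tau\le\frac18$ and $0$ for $\tau\ge\frac14$. The other block is obtained by applying to the Levi matrix a smooth function $\psi:\R\to[0,1]$ which equals $1$ on $(-\infty,-c_2]$ and $0$ on $[0,\infty)$.

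The contribution of $\chi''$ to $\mathcal R$ is $\chi''|e_0\tau|^2(|u_0|^2-\Theta_{00}|u|^2)$, which is nonnegative. For the contribution of $\chi'$, diagonalize the Levi form at a point, with eigenvalues $h_a$, $a\ge1$. Up to $O(c_2)\chi'|u|^2$, the squared component of $u$ with multi-index $S$ is multiplied by
$$\chi'\Big(\sum_{a\in S\setminus\{0\}}h_a-\sum_a\psi(h_a)h_a\Big)\ \ge\ \chi'\Big(\sum_{a\notin S,\ h_a<0}|h_a|-O(c_2)\Big).$$
Since $|S|=l$, the last sum is at least $c_1$. So $\mathcal R\ge\frac12c_1\chi'|u|^2$ for small $c_2$, and the lemma follows for large $\lambda_0$.
\end{proof}

\begin{lemma}\label{linear}
Let $\phi$ be admissible, $F=F(\phi)$, $\frac12\le a\le\frac34$ and $0<r\le\frac1{20}$. There is a smooth section $v$ on $\{\tau<a\}$, vanishing for $\tau\le r$, such that
\begin{align}
\|F-L_\phi v\|_{0,a-r}&\le Cr^{-C}\big(\|F\|_{d,a}^2+\|F\|_{0,3r}\big),\label{lin1}\\
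\|v\|_{d',a-r}&\le Cr^{-C}\|F\|_{d,a},\label{lin2}\\
\|v\|_{k,a-r}&\le C_kr^{-C_k}\big(1+\|\phi\|_{k+d}\big)\qquad\text{for all }k.\label{lin3}
\end{align}
\end{lemma}

\begin{proof}
Fix a smooth convex function $b\ge0$ on $(0,\infty)$ with $b'(y)=-y^{-2}$ near $0$ and $b=0$ on $[1,\infty)$. On the interval $(r,a)$ put
$$\sigma=\min(\tau-r,a-\tau),\qquad h=b(\sigma/r),\qquad \chi'=\lambda(1+h'^2),$$
with $\chi=\lambda\tau$ on $[2r,a-r]$. Here $\lambda\ge\max(\lambda_0,1)$ is a constant fixed below. This weight satisfies the hypotheses of Lemma \ref{carleman}, and $|\chi^{(k+1)}|\le C_k\sigma^{-4-k}$. Since $\chi/2+h$ is nondecreasing, we have
\begin{equation}\label{weights}
e^{\chi/2}\le Ce^{-h}\ \text{ for }\tau\le a-r,\qquad\text{and}\qquad e^{-h}\le C_k(\sigma/r)^k\ \text{ for all }k .
\end{equation}

Multiply $F$ by a cutoff at scale $r$ which is $0$ for $\tau\le2r$ and $1$ for $\tau\ge3r$, and call the result $\tilde F$. Note that $\chi\ge0$ on its support. By Lemma \ref{carleman} and the Riesz representation theorem, there is a solution of
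$$LL^*u+B^*Bu=\tilde F\quad\text{on }Y\times(r,a),\qquad\|u\|_\chi\le C\|F\|_{0,a}.$$
The operator is elliptic with scalar principal symbol, so $u$ is smooth. On a ball of radius $c\sigma^4$, with $c$ small, the weight is comparable to a constant. After rescaling the ball to unit size, all derivatives of $\chi$ are bounded. Apply \eqref{interior} on such balls and sum over a cover of bounded multiplicity. This gives
\begin{equation}\label{weighted}
\|\sigma^{C_k}\nabla^ku\|_\chi\le C_kr^{-k}\big(\|F\|_{k,a}+(1+\|\phi\|_{k+d_0})\|F\|_{0,a}\big),
\end{equation}
where $d_0$ depends only on the dimension. We take $d$ large compared with $d_0+d'$.

Put $v=L^*u$. By \eqref{weights} and \eqref{weighted}, $v$ vanishes to infinite order at $\tau=r$, so it extends smoothly by zero. The same estimates, with the product and composition inequalities of \ref{app-bg}, give \eqref{lin2} and \eqref{lin3}.

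It remains to estimate $R=\tilde F-Lv=B^*Bu$. It satisfies
\begin{equation}\label{residual}
BR=B\tilde F-BLv,\qquad L^*R=(BL)^*Bu .
\end{equation}
By (D2), $\|B\tilde F\|_\chi\le Cr^{-1}\|F\|_{0,3r}$. Differentiating (D2) with respect to $\phi$ shows that $BL$ is an operator of order at most two whose coefficients are linear in the $1$-jet of $F$. On $\{0<\tau<a\}$ their $C^2$-norms are therefore at most $C\|F\|_{d,a}$.

The factor $e^{-h}$ absorbs every negative power of $\sigma$, and $Y$ is complete. Hence, by \eqref{weighted} and a cutoff argument, Lemma \ref{carleman} applies to $e^{-h}R$. It gives
$$\|\sqrt{\chi'}\,e^{-h}R\|_\chi\le C\big(\|e^{-h}BR\|_\chi+\|e^{-h}L^*R\|_\chi+\|h'e^{-h}R\|_\chi\big),$$
with $C$ independent of $\lambda$. Since $\chi'\ge\lambda h'^2$, we can fix $\lambda$ so that the last term is absorbed. Now \eqref{weights}--\eqref{residual} bound $\|e^{-h}R\|_\chi$ by the right side of \eqref{lin1}. Finally, $e^{-h-\chi/2}$ is bounded below for $\tau\le a-r$, and $F-\tilde F$ is supported in $\{\tau\le3r\}$. This proves \eqref{lin1}.
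\end{proof}

\subsection{The iteration}

\begin{thrm}\label{cauchy}
For a Dolbeault system and all sufficiently small $\varepsilon$, there is an admissible $\phi$ with $F(\phi)=0$ on $\{0\le\tau<\frac12\}$. If $F$ commutes with a bounded linear involution of the bundles which covers an isometry of $Y$, then $\phi$ can be chosen invariant.
\end{thrm}

\begin{proof}
We use Moser's scheme \cite{Mo}. The point is that (D4) lets $r$ tend to zero more slowly than any power of the error, so the factors $r^{-C_k}$ do no harm.

Put $b=d+10$ and $c=2d+4$, and fix an integer $k_*>(b+c)d+2b+c+d+2$. For a large $N_0$ let $N_{\nu+1}=N_\nu^{3/2}$. Let $r(N)$ be the largest $r\le\frac1{20}$ such that $\|F(0)\|_{0,3r}\le N^{-2b}$ for all $\varepsilon$. By (D4) and Taylor's formula, $\|F(0)\|_{0,3r}\le C_kr^k$ for every $k$. So $r(N)^{-1}$ grows more slowly than any positive power of $N$. Set
$$r_\nu=6^{-\nu}r(N_\nu),\qquad a_0=\tfrac34,\qquad a_{\nu+1}=a_\nu-2r_\nu>\tfrac12 .$$
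Any given inequality $Cr_\nu^{-C}\le N_\nu$ holds for all $\nu$ if $N_0$ is large enough. For fixed $N_0$, it holds for all large $\nu$.

Starting from $\phi_0=0$, we construct admissible sections $\phi_\nu$, vanishing for $\tau\le3r_\nu$, such that
\begin{equation}\label{induction}
\|F(\phi_\nu)\|_{0,a_\nu}\le N_\nu^{-b},\qquad 1+\|\phi_\nu\|_{k_*}\le N_\nu^{c},\qquad \|\phi_{\nu+1}-\phi_\nu\|_d\le N_\nu^{-1}.
\end{equation}
We first choose $N_0$ large enough for the finitely many constants in the induction step, and so that $\sum N_\nu^{-1}<c_0$. We then take $\varepsilon$ so small that $\|F(0)\|_0\le N_0^{-b}$.

Suppose that $\phi_\nu$ is given, and write $N=N_\nu$, $F=F(\phi_\nu)$, $L=L_{\phi_\nu}$. Since $\|F\|_{k_*-1}\le CN^c$, interpolation gives $\|F\|_{d,a_\nu}\le N^{1-b}$. Take $v$ from Lemma \ref{linear} with $a=a_\nu$ and $r=r_\nu$. Cut it off between $\tau=a_{\nu+1}$ and $\tau=a_\nu-r_\nu$ to obtain a section $w$ on $W$. Then
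$$\|w\|_{d'}\le N^{2-b},\qquad\|w\|_{k_*-d}\le N^{1+c}.$$

Define $\phi_{\nu+1}=\phi_\nu-S_Nw$, with the smoothing operator of \ref{app-bg}. As $N^{-1}\le r_\nu/2$, this section vanishes for $\tau\le r_\nu/2$, hence for $\tau\le3r_{\nu+1}$. Also
$$\|S_Nw\|_d\le CN^{d+2-b}\le N^{-1},\qquad 1+\|\phi_{\nu+1}\|_{k_*}\le N^c+CN^{d+1+c}\le N^{3c/2}.$$
On $\{0<\tau<a_{\nu+1}\}$ we have
$$F(\phi_{\nu+1})=(F-Lv)+L(w-S_Nw)+\text{a remainder quadratic in the $1$-jet of }S_Nw .$$
Since $F=F(0)$ for $\tau\le3r_\nu$, the $L^2$-norms of the three terms are at most
$$N(N^{2-2b}+N^{-2b}),\qquad CN^{d+2+c-k_*},\qquad CN^{4-2b}.$$
Their sum is at most $N^{5-2b}\le N^{-3b/2}$. This proves \eqref{induction}.

Now fix any $k\ge k_*$. By \eqref{lin3}, for all large $\nu$,
$$1+\|\phi_{\nu+1}\|_k\le N_\nu^{d+2}\big(1+\|\phi_\nu\|_k\big).$$
As $N_\nu^{d+2+c}=N_{\nu+1}^c$, it follows that $\|\phi_\nu\|_k\le C_kN_\nu^c$, with an exponent independent of $k$. Interpolating with the last inequality of \eqref{induction}, we see that $\phi_\nu$ converges in every $H^k$. The limit is the required solution.

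In the presence of an involution, replace $S_Nw$ by its invariant part at each step. This replaces $F-LS_Nw$ by its invariant part, so the estimates persist.
\end{proof}

\section{Solution to the filling problem}

We return to a qc manifold $(M,H)$ and its bundles $P\to Y\to M$. Fix a metric $\hat g$ in the conformal class, and use only local sections $\hat\eta$ with this metric. Then $|q|$ is a global function on $P$.

\subsection{The formal solution}

In a local trivialization of $P$ consider the vector field $|q|^{-2}\sum_s(\bar qiq)_s\hat\xi_s$. Patching these fields by a partition of unity on $M$, we obtain a $\C^*$-invariant vector field $T$ on $P$ with
$$j_*T=-T,\qquad\eta_1(T)=|q|^2,\qquad\alpha(T)=0 .$$
Let $t$ be the second coordinate on $P\times\R$, and let $\C^*$ and $j$ act on the first factor. A complex one-form $\alpha_0$ on an invariant neighborhood of $P$ is \emph{homogeneous} if it vanishes on the $\C^*$-orbits, $\lambda^*\alpha_0=\lambda^2\alpha_0$ for $\lambda\in\C^*$, and $j^*\alpha_0=\bar\alpha_0$. It is an \emph{approximate solution} if, in addition, its Taylor series along $t=0$ is
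\begin{equation}\label{formal}
\hat\alpha=\sum_{k\ge0}\frac{(it)^k}{k!}\,\mathcal L_T^k\alpha .
\end{equation}

A homogeneous form can be viewed as a one-form $\sa$ on $Y\times\R$ with values in a line bundle $\mathcal O(2)$, of degree two on the spheres $Y_x$. Locally $\alpha_0=z\sa$, where $z$ is a fiber coordinate of weight two, and
\begin{equation}\label{cone}
d\alpha_0=dz\wedge\sa+z\,d\sa .
\end{equation}
Both $\sa\wedge(d\sa)^k$ and the restriction of $d\sa$ to $\ker\sa$ are independent of the trivialization. By \eqref{cone}, $d\alpha_0$ is complex symplectic if and only if $\sa\ne0$, this restriction has rank $2m-2$, and its radical is complementary to the conjugate of the radical. In that case the radical is the $(0,1)$-bundle of a complex structure on $Y\times\R$. The cone is then a holomorphic principal bundle, and $\sa$ is a holomorphic contact form.

\begin{lemma}\label{approx}
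Approximate solutions exist. For each of them, $\sa\wedge(d\sa)^m$ vanishes to infinite order at $t=0$, and $d\alpha_0$ is complex symplectic at the points of $P$. For the resulting complex structure along $Y$, the spheres $Y_x$ are holomorphic, and the Levi form of $t$ has $2p+1$ negative and $2p'+1$ positive eigenvalues.
\end{lemma}

\begin{proof}
Every term of \eqref{formal} is homogeneous, so existence follows from Borel's lemma. The series is the Taylor series of the pull-back of $\alpha$ by the flow map of $T$, with $it$ substituted for the time. This operation commutes with $d$ and with wedge products. Hence $(d\hat\alpha)^{m+1}=0$ by Lemma \ref{CR}, and \eqref{cone} gives the vanishing of $\sa\wedge(d\sa)^m$ to infinite order.

At $t=0$, the form $d\alpha_0$ is the pull-back of $d\alpha$ by the linear map which fixes $TP$ and sends $\partial_t$ to $iT$. Its kernel is $K\oplus\C(\partial_t-iT)$, which is complementary to its conjugate. In particular $JT=\partial_t$, and the pull-back of $\db t$ to $Y$ is $\frac i2\eta_1/|q|^2$. The remaining assertions follow from Lemma \ref{CR}.
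\end{proof}

\subsection{Rescaling}

\begin{lemma}\label{rescale}
Given two approximate solutions, there are a smooth function $u>0$ on $M$ and $j$-invariant metrics $\gamma_\varepsilon$ on $Y$, of uniformly bounded geometry, with the following properties for small $\varepsilon$. Put $\delta=\varepsilon u$ and $t=\delta^2\tau$. Let $\sa_0,\sa_1$ be the two $\mathcal O(2)$-valued forms multiplied by $\delta^{-2}$, on $W=Y\times[-2,2]$.
\begin{enumerate}
\item The form $\sa_0$ is bounded. There is a bounded splitting $\C TW=\ell\oplus D\oplus K_0$, invariant under $j$ composed with conjugation, such that $\ker\sa_0=D\oplus K_0$ and $d\sa_0(D,K_0)=0$. The restrictions $\sa_0|_\ell$ and $d\sa_0|_D$ have bounded inverses, and $D$ has rank $2m-2$.
\item $K_0$ is the $(0,1)$-bundle of a bounded almost complex structure $J_0$. The Levi form of $\tau$ has $2p+1$ negative and $2p'+1$ positive eigenvalues, all bounded away from zero.
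\item The same holds for $\sa_1$, with a structure $J_1$. The tensors $d\sa_0|_{K_0}$ and $J_1-J_0$ vanish to infinite order at $\tau=0$, and their $H^k(W)$-norms are at most $C_k\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Reduce the structure group of $(H,\hat g)$ to a maximal compact subgroup, and extend the resulting positive metric on $H$ to a Riemannian metric $\gamma$ on $M$. Choose an $SO(3)$-connection on $\{|q|=1\}$, and use it to extend the round metrics of the $Y_x$ to a tensor $\gamma^v$ on $Y$. It also gives a unitary connection on $\mathcal O(2)$. Set
$$\gamma_\varepsilon=\delta^{-2}\gamma+\delta^{-4}\sum\hat\eta_s^2+\gamma^v .$$

Around each $x\in M$ take coordinates $(y,w)\in\R^{4n}\times\R^3$ such that, at $x$, $\hat\eta=dw$ and $\partial_y$ is a frame of the reduced structure. Give $y$ weight one and $w$ weight two. After adding a quadratic polynomial in $y$ to $w$, the form $\hat\eta$ agrees with the standard form of the quaternionic Heisenberg group up to terms of weight at least three. Now substitute
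$$(y,w,t)=\big(\delta(x)\tilde y,\ \delta(x)^2\tilde w,\ \delta(x)^2\tilde t\,\big),$$
leaving $q$ unchanged, and let the new variables range over a fixed bounded set. In what follows, $C_k(x)$ denotes a locally bounded function on $M$ which does not depend on $u$ or $\varepsilon$.

Up to errors of $C^k$-size $C_k(x)\delta(x)$, the form $\delta(x)^{-2}\alpha$ equals the corresponding form $\alpha^\flat$ of the Heisenberg group, and $\delta(x)^2T$ equals $T^\flat=|q|^{-2}\sum(\bar qiq)_s\partial_{\tilde w_s}$. An approximate solution is $\alpha+it\,T\lrcorner\,d\alpha+O(t^2)$. Multiplied by $\delta(x)^{-2}$, it therefore agrees to the same accuracy with the fixed form
\begin{equation}\label{model}
\alpha^\flat+i\tilde t\;T^\flat\lrcorner\,d\alpha^\flat .
\end{equation}

Take $u=\sum c_\nu\psi_\nu$, where $(\psi_\nu)$ is a locally finite partition of unity with compact supports. Let the positive constants $c_\nu$ decrease so fast that all these charts are defined and that, for every $k$, the product of $C_k(x)$ with the $C^k$-norm of $u$ near $x$ is bounded and square integrable on $M$. Then the errors above are $O(\varepsilon)$, uniformly in $x$. Each derivative in the new variables carries a factor $\varepsilon u(x)$, so also $\delta/\delta(x)=1+O(\varepsilon)$ in every $C^k$. Thus, up to $O(\varepsilon)$, we have $\tau=\tilde t$, both $\sa_0$ and $\sa_1$ are given by \eqref{model}, and $\gamma_\varepsilon$ is a fixed product of a left-invariant metric and a round one. This proves bounded geometry and the boundedness of the forms.

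The model \eqref{model} satisfies $\sa\wedge(d\sa)^m=0$, as one sees by letting $\varepsilon\to0$. By Lemma \ref{approx} for the Heisenberg group, its differential is complex symplectic near the fiber over the origin, and $\tilde t$ has the stated Levi signature there. The model is invariant under dilations up to a constant factor, so both facts hold everywhere.

Consequently $d\sa_0$ on $\ker\sa_0$ has $2m-2$ singular values bounded away from zero, while the others are $O(\varepsilon)$. Let $D$ and $K_0$ be the corresponding spectral subspaces, which are orthogonal for $d\sa_0$, and let $\ell=(\ker\sa_0)^\perp$. This proves (1) and (2).

For (3), the tensor $d\sa_0|_{K_0}$ is obtained from $\sa_0\wedge(d\sa_0)^m$ by a bounded linear operation. The difference $J_1-J_0$ is obtained in the same way from the $1$-jet of $\sa_1-\sa_0$. Before rescaling, both of these data are $O(t^\infty)$. So their $C^k$-norms in the chart at $x$ are at most $C_k(x)\delta(x)^{2n+4}$. The volume density of $\gamma_\varepsilon$ is at most $C_0(x)\delta^{-4n-6}$. The choice of $u$ now gives the Sobolev bounds.
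\end{proof}

\subsection{The contact form and the twistor lines}

\begin{prop}\label{exact}
There is an approximate solution whose differential is complex symplectic for $t\ge0$ near $P$. If $p'\ge1$, this can be achieved on both sides of $P$.
\end{prop}

\begin{proof}
Use the setting of Lemma \ref{rescale}. Let $\phi$ be an $\mathcal O(2)$-valued one-form vanishing on $\ell\oplus D$, with small $1$-jet, and put $\sa=\sa_0+\phi$. Then $D\subset\ker\sa$, and
$$K_\phi=\{Z\in\ker\sa:\ d\sa(Z,D)=0\}$$
is a graph over $K_0$. It is the $(0,1)$-bundle of an almost complex structure $J_\phi$. Identify $K_\phi$ with $K_0$ by projection along $\ell\oplus D$, and define
$$F(\phi)=d\sa|_{K_\phi}.$$
We check that this is a Dolbeault system of degree two with $E=\mathcal O(2)$.

For $Z\in K_0$, let $Z_\phi\in K_\phi$ be its lift. When $\phi$ varies in the direction $v$, the variation of $Z_\phi$ lies in $\ell\oplus D$. Its $\ell$-component involves no derivative of $v$, because $\sa(Z_\phi)=0$. Its $D$-component does not affect $F$, because $d\sa(D,K_\phi)=0$. So $L_\phi v=dv|_{K_\phi}$ up to terms of order zero, and $L_\phi$ has the symbol of $\db$.

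In a local trivialization, write
$$d\sa=\sa\wedge\vartheta+\omega+\tilde F,$$
where $\omega$ is annihilated by $\ell\oplus K_\phi$, and $\tilde F$ is the extension of $F(\phi)$ annihilated by $\ell\oplus D$. The form $\omega$ is a sum of products of two one-forms vanishing on $K_\phi$, so $d\omega|_{K_\phi}=0$. Hence $d^2\sa=0$ gives the Bianchi identity
$$\big(d\tilde F+\vartheta\wedge\tilde F\big)\big|_{K_\phi}=0 .$$
The operator on the left has the symbol of $\db$. Patching these local operators by a bounded partition of unity gives $B_\phi$. This proves (D1) and (D2). Conditions (D3) and (D4) follow from Lemma \ref{rescale}, since $2p+1\ge3$.

The operator $F$ commutes with $\phi\mapsto\overline{j^*\phi}$. By Theorem \ref{cauchy}, there is an invariant $\phi$, zero for $\tau\le0$, with $F(\phi)=0$ for $0\le\tau<\frac12$. There $K_\phi$ is the radical of $d\sa$ on $\ker\sa$. So $\delta^2\sa$ defines the required form. If $p'\ge1$, apply Theorem \ref{cauchy} also with $-\tau$ in place of $\tau$, and add the two corrections.
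\end{proof}

The structure $J=J_\phi$ just obtained is smooth on both sides of $Y$, is reversed by $j$, and is integrable for $t\ge0$. The next lemma holds for any such structure which is induced for $t\ge0$ by an approximate solution.

\begin{lemma}\label{lines}
The spheres $Y_x$ have normal bundle $\mathcal O(1)^{2n+2}$. The $j$-invariant holomorphic spheres close to them are the fibers of a smooth fibration of a neighborhood of $Y$ over a manifold of dimension $4n+4$, which contains $M$ as a separating hypersurface.
\end{lemma}

\begin{proof}
The Nijenhuis tensor vanishes along $Y$, so the normal bundle $\mathcal N$ of $Y_x$ is holomorphic. It has rank $2m-2$. The form $\sa\wedge(d\sa)^{m-1}$ identifies $\det T^{1,0}$ with $\mathcal O(2m)$, so $\mathcal N$ has degree $2m-2$.

Varying $x$ gives a linear map $\C T_xM\to H^0(\mathcal N)$. Its evaluation at $y\in Y_x$ is onto, and the kernel is the projection $K_y$ of $K$ to $\C T_xM$. If $\mathcal N$ had a summand of degree $\le0$, then $\mathcal N^*$ would have a nonzero section. This would give a nonzero covector at $x$ annihilating every $K_y$. But by Lemma \ref{CR}, $K_y+K_{jy}$ is the hyperplane $\ker\eta_1$, which varies with $y$. So every summand has positive degree, and hence degree one.

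By \ref{app-geom}, the nearby holomorphic spheres form a smooth manifold with tangent space $H^0(\mathcal N)\cong\C^{4n+4}$, on which $j$ acts antilinearly. The fixed set of $j$ is a manifold of real dimension $4n+4$ containing $M$. An invariant section which vanishes at $y$ also vanishes at $jy$, so it is zero. Thus the invariant sections map isomorphically onto each $\mathcal N_y$.

The evaluation map of the family of invariant spheres is therefore a local diffeomorphism along $Y$. It is the identity on $Y$, so it is a diffeomorphism between neighborhoods of $Y$. Since the spheres are compact, we may take these neighborhoods to be unions of spheres.
\end{proof}

\subsection{Existence and uniqueness}

\begin{thrm}\label{main}
Let $(M,H)$ be a smooth qc manifold of dimension $4n+3\ge7$ and of any signature, integrable if $n=1$. Then $(M,H)$ has a filling. Any two fillings are isomorphic near $M$, by a unique germ of isomorphism which is the identity on $P$.

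In particular, $H$ is the conformal infinity of a quaternionic K\"ahler metric \eqref{asympt} on $M\times(0,1)$, which is Riemannian if the qc structure is definite.
\end{thrm}

\begin{proof}
\emph{Existence.} Write $\alpha$ for the form given by Proposition \ref{exact}. Let $X\cong M\times[0,1)$ parametrize the spheres of Lemma \ref{lines} which lie in $\{t\ge0\}$. Let $\U\subset P\times\R$ be the preimage of their union.

The fiber $\U_x$ over $x\in X$ is a holomorphic principal bundle over a rational curve. Its holomorphic functions of weight two are the sections of a line bundle of degree two. As $x$ varies they form a smooth vector bundle of rank three, with the real structure $\zeta\mapsto\overline{\zeta\circ j}$. They satisfy one quadratic relation. This relation is real, and it is definite because $j$ has no fixed point on the curve. So we can choose locally a smooth real basis $\zeta_s$ with $\sum\zeta_s^2=0$.

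Over $M$, the sections of $P$ give such bases by \eqref{shape-alpha}, and we use the orientation that they define. Oriented bases identify $\U$ locally with $(\Hq^*/\pm1)\times X$, and the transition maps are right multiplications. Thus $\U$ is a principal bundle extending $P$, on which $\C^*$ and $j$ act as before.

The form $\alpha$ has type $(1,0)$, its differential has type $(2,0)$, and $q_1,q_2$ are holomorphic along the fibers. So $\alpha$ contains no $d\bar q_1,d\bar q_2$, and its coefficients are holomorphic in $(q_1,q_2)$. By homogeneity, its components along $X$ are quadratic polynomials in $q_1,q_2$, and its restriction to a fiber is a multiple of $q_1dq_2-q_2dq_1$. Hence $\alpha$ has the shape \eqref{shape-alpha}. The equation $j^*\alpha=\bar\alpha$ says that $A_s$ and $f$ are real.

Define $\eta$ by \eqref{shape}. An equivariant form is determined by its $\alpha$, so $\eta$ is globally defined and pulls back to the tautological form on $P$. In particular $f=0$ on $M$. Along $P$ we have $\partial_t=I_1T$, and \eqref{vertical} gives
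$$d\mu(\partial_t)=G(V_0,I_1T)=-2\eta_1(T)<0 .$$
So $\rho=-f$ is a defining function, positive inside near $M$. We have constructed a filling, and Proposition \ref{metric} gives the metric.

\emph{Uniqueness to infinite order.} Let $(\U,\eta)$ be any filling. By the last formula, $I_1T$ points inward. The Cauchy problem
$$\partial_t\Psi=I_1\,d\Psi(T),\qquad\Psi|_{t=0}=\mathrm{id}_P,$$
has a unique formal power series solution, which therefore commutes with $\C^*$ and $j$. Write it as the exponential of an invariant vector field, using an invariant collar and an invariant metric, and apply Borel's lemma. This gives a diffeomorphism $\Psi$ between neighborhoods of $P$ in $P\times[0,\infty)$ and in $\U$, which commutes with $\C^*$ and $j$ and solves the problem to infinite order.

To infinite order, $d\Psi(\partial_t-iT)$ has type $(0,1)$. So the contractions of $\partial_t-iT$ with $\Psi^*\alpha$ and with $d\Psi^*\alpha$ vanish to infinite order. This forces the Taylor series of $\Psi^*\alpha$ to be \eqref{formal}. After a smooth extension to $t<0$, two fillings thus give two approximate solutions which are exact for $t\ge0$. Apply Lemma \ref{rescale} to them. The structures $J_0$ and $J_1$ are then integrable for $\tau\ge0$.

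\emph{Exact uniqueness.} For a small real vector field $\phi$ on $W$, let $\Phi=\exp\phi$ and
$$F(\phi)=\tfrac12\,\Pi_\phi^{-1}\big(d\Phi+J_1\circ d\Phi\circ J_0\big).$$
Here $\Pi_\phi$ is parallel transport along the geodesics defining $\Phi$, for the $J_1$-linear part of the Levi-Civita connection. So $F(\phi)$ is a $(0,1)$-form for $J_0$ with values in $E=(TW,J_1)$. Under the identification $v\mapsto\Pi_\phi^{-1}(d\exp)_\phi v$, its linearization has the symbol of $\db$.

An admissible $\phi$ satisfies $|\phi|\le Cc_0\tau$, so $\Phi$ preserves the side $\tau>0$. On that side a bounded local $(1,0)$-coframe $\vartheta^a$ for $J_1$ satisfies $d\vartheta^a=\sum\vartheta^a_b\wedge\vartheta^b$ with bounded forms $\vartheta^a_b$. The components of $\Pi_\phi F(\phi)$ are $F^a=(\Phi^*\vartheta^a)^{0,1}$. Since $J_0$ is integrable there,
$$\db F^a-\sum_b(\Phi^*\vartheta^a_b)^{0,1}\wedge F^b=0 .$$
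Patching as before gives $B_\phi$. Also $F(0)=\frac12(J_1-J_0)J_0$. By Lemma \ref{rescale}, we have a $j$-invariant Dolbeault system of degree one. Theorem \ref{cauchy} gives a biholomorphism $\Phi$ between one-sided neighborhoods of $Y$, which commutes with $j$ and equals the identity to infinite order along $Y$.

The bundle-valued form $\sa_0\wedge\Phi^*\sa_1$ is holomorphic and vanishes to infinite order along $Y$. It is zero near $Y$ by \ref{app-geom}. Hence $\Phi$ has a unique lift to the cones which preserves $\alpha$. The lift is holomorphic, commutes with $\C^*$ and $j$, and is the identity on $P$. By Lemma \ref{lines}, it maps fibers of the first filling to fibers of the second. On each fiber it acts on the $\zeta_s$ by an element of $\R^+\times O(3)$, which lies in $\R^+\times SO(3)$ by continuity. So the lift commutes with $\Hq^*$, and therefore it preserves $\eta$.

Finally, an automorphism of a filling which fixes $P$ preserves $I_1$, so its differential along $P$ is the identity. Being an isometry of $G$, it is the identity near $P$.
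\end{proof}

\section{Real analyticity}

\subsection{Two-sided fillings}

\begin{thrm}\label{analytic}
If $(M,H)$ has a two-sided filling, then $M$ has a real analytic atlas in which $H$ is analytic. Conversely, an analytic qc structure has a two-sided filling near each point.

Every smooth qc structure of indefinite signature has a two-sided filling, and so is real analytic.
\end{thrm}

\begin{proof}
For a two-sided filling, $\U/\C^*$ is a complex manifold. Near $M$ its fibers over $X$ have normal bundle $\mathcal O(1)^{2n+2}$, by Lemma \ref{lines}. By Kodaira's theorem (see \ref{app-geom}), $X$ is locally the set of real points of a holomorphic family of curves. Hence $X$ and the projection onto it are real analytic, and the bases $\zeta_s$ can be chosen analytic. Since $\alpha$ is holomorphic, $A$ and $f$ are then analytic. So are $M=\{f=0\}$ and $H=\ker A|_{TM}$.

If $H$ is analytic, then so are $P$ and $\alpha$, and locally on $M$ we may choose $T$ analytic. Since the spheres $Y_x$ are compact, the series \eqref{formal} converges on an invariant neighborhood of each fiber of $P$. Its sum solves \eqref{main-eq} on both sides. If the signature is indefinite, Proposition \ref{exact} gives a solution on both sides. In either case, the existence proof of Theorem \ref{main} applies on both sides.
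\end{proof}

The first paragraph of this proof also shows that $G$ is analytic in the interior of any filling, near $M$. This has a consequence for structures which are merely smooth.

\begin{cor}\label{ucp}
If a connected smooth qc manifold is locally equivalent to the homogeneous model on a nonempty open set, then it is so everywhere.
\end{cor}

\begin{proof}
The model is filled by a domain in the flat space $\Hq^{p+1,p'+1}$. By uniqueness, $G$ is flat on an open subset of $\U$. By analyticity and continuity, it is flat on a neighborhood of $P$. The field $V_0$ is a gradient and $\mathcal L_{V_0}G=2G$, so $\nabla V_0=\mathrm{id}$. Thus there are local flat quaternionic coordinates in which $V_0$ is the Euler field. By \eqref{vertical}, they identify $P$ with the null cone, and the $V_s$ and $\eta_s$ with the standard ones.
\end{proof}

\subsection{A non-analytic example}

The following example is a hyperk\"ahler quotient \cite{HKLR} with a continuous family of factors. Superpositions of this kind are familiar for toric self-dual Einstein metrics; compare \cite{CS}.

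\begin{prop}\label{example}
For each $n\ge2$, there is a smooth definite qc structure on $S^{4n+3}$ which is not real analytic in any atlas. It has no two-sided filling.
\end{prop}

\begin{proof}
Let $Q(x)\in\Hq$ be a smooth solution of $Qi\bar Q=x$, homogeneous of degree $\frac12$, defined for $x\in\im\Hq$ off the closed ray through $-i$. Let $d\varpi=\varepsilon e^{-1/\sigma}d\sigma$ on $(0,1)$, and let $\kappa=1+\int\sigma\,d\varpi$. For $w\in\Hq$ with $|w|\le1$ and $y\in\Hq^n$, put
$$Q_\sigma=Q\big((1+\sigma)i-wi\bar w\big),\qquad f=|w|^2+|y|^2-\kappa+\int|Q_\sigma|^2d\varpi .$$
With the abbreviation $\Lambda(v)=\im(dv\,\bar v)$, define
$$\eta=\Lambda(qw)-\kappa\Lambda(q)+\sum_a\Lambda(qy_a)+\int\Lambda(qQ_\sigma)\,d\varpi .$$
This has the shape \eqref{shape} with the function $f$ above.

The argument of $Q$ has $i$-component at least $\sigma$. So each derivative of $Q_\sigma$ is bounded by a power of $1/\sigma$. Hence $f$ and $\eta$ are smooth up to $|w|=1$, and they tend smoothly to the standard ones as $\varepsilon\to0$. On $|w|=1$ we have $f\ge|y|^2$, and $f(1,0)=0$. For small $\varepsilon$, a small smooth extension of the perturbation keeps $f$ increasing in $|w|$ beyond $|w|=1$. Thus $X=\{|w|\le1,\ f\le0\}$ is a smooth closed ball, and its boundary $M$ contains $(1,0)$.

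Put $x_1=qwi\bar w\bar q$ and $x_2=qi\bar q$. For $v=v_1+v_2j$, the $j$-part of $vi\bar v$ is $-2iv_1v_2$, and that of $d\Lambda(v)$ is $2\,d\log v_1\wedge d(v_1v_2)$ where $v_1\ne0$. For $v=qw,\ q,\ qQ_\sigma$, the function $vi\bar v$ equals $x_1$, $x_2$, $(1+\sigma)x_2-x_1$ respectively. So each of these terms of $d\alpha$ lies in the ideal generated by $dz_1$ and $dz_2$, where $z_1,z_2$ are the $j$-parts of $x_1,x_2$. It follows that $d\alpha$ has rank at most $2n+4$. Being close to the standard form, it is complex symplectic. Moreover $z_1$, $z_2$ and the complex components of the $qy_a$ are holomorphic. By Lemma \ref{HK}, the quotient $\mathcal V^\perp/\mathcal V$ from Proposition \ref{metric} gives a definite qc structure on $M$, and $X$ is a filling of it.

Suppose that this structure were analytic near $(1,0)$. By Theorems \ref{analytic} and \ref{main}, the filling would extend analytically across that point. The Levi form of $\mu$ has a negative eigenvalue, so holomorphic functions on $\{\mu<0\}$ extend across the boundary by Levi's theorem. By equivariance, $x_1$, $x_2$ and $|qy|^2$ extend analytically. On the inner side,
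$$\mu-|qy|^2=\Upsilon(x_1,x_2):=|x_1|-\kappa|x_2|+\int|(1+\sigma)x_2-x_1|\,d\varpi .$$
The map $(x_1,x_2)$ is a submersion at $q=w=1$, $y=0$. So there is an analytic function on a ball around $(i,i)$ which agrees with $\Upsilon$ on a nonempty open subset.

The function $\Upsilon$ is analytic off the set $\{x_1=(1+\sigma)x_2,\ \sigma\ge0\}$. This set has codimension two, so the two functions agree on its complement. But
$$\Delta_{x_1}\Upsilon=\frac2{|x_1|}+\int\frac{2\,d\varpi}{|(1+\sigma)x_2-x_1|}$$
is unbounded near every point of that set with $0<\sigma<1$. This is a contradiction. The last assertion follows from Theorem \ref{analytic}.
\end{proof}

\section{Appendix}

We record the standard results used above.

\subsection{Bounded geometry}\label{app-bg}

A complete metric has bounded geometry if its injectivity radius is bounded below and each covariant derivative of its curvature is bounded. There is then a cover by normal charts of fixed radius and finite multiplicity, with a partition of unity whose derivatives are bounded \cite[Appendix 1]{Sh}. We call a bundle, tensor or operator \emph{bounded} if each derivative of its local expression in these charts is bounded, uniformly in the chart and in $\varepsilon$.

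The Euclidean inequalities of \cite[Part II]{Ha2} carry over by summing over the charts. We use the Sobolev embeddings, the interpolation inequality
$$\|u\|_{k,a}\le C\|u\|_{0,a}^{1-k/k'}\|u\|_{k',a}^{k/k'}\qquad(k\le k',\ \tfrac12\le a\le1),$$
and the product and composition inequalities. The latter give
$$\|F(\phi)-F(0)\|_k\le C_k\|\phi\|_{k+1}$$
for admissible $\phi$. They also bound the $C^k$-norm of a bounded function of the $3$-jet of $\phi$ by $C_k(1+\|\phi\|_{k+d_0})$, where $d_0$ depends only on the dimension.

Convolution in the charts with a compactly supported kernel having $k_*$ vanishing moments gives smoothing operators $S_N$. They enlarge supports by at most $1/N$ and satisfy
$$\|S_Nu\|_{k+k'}\le C_{k,k'}N^{k'}\|u\|_k\quad(k,k'\ge0),\qquad \|u-S_Nu\|_1\le CN^{1-k}\|u\|_k\quad(1\le k\le k_*).$$

\subsection{Interior estimates}

Let $\square$ be a second order system on the unit ball $\mathbb B$, with uniformly elliptic real scalar principal part. Let $|\square|_k$ be the $C^k$-norm of its coefficients, and suppose that $|\square|_1$ is bounded. Then
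\begin{equation}\label{interior}
\|u\|_{H^{k+2}(\frac12\mathbb B)}\le C_k\Big(\|\square u\|_{H^k(\mathbb B)}+|\square|_k\big(\|\square u\|_{L^2(\mathbb B)}+\|u\|_{L^2(\mathbb B)}\big)\Big).
\end{equation}
For $k=0$ this is the usual interior estimate. The general case follows by differentiating the equation and inducting on nested balls. One uses the interpolation inequalities $|\square|_a|\square|_{k-a}\le C|\square|_k$ and $|\square|_a\|v\|_{H^{k-a}}\le C(\|v\|_{H^k}+|\square|_k\|v\|_{L^2})$.

\subsection{Complex geometry}\label{app-geom}

\emph{Hitchin's lemma} \cite[Lemma 6.8]{Hi}. If the three fundamental forms of an almost hyper-Hermitian structure are closed at a point, then the three almost complex structures are parallel at that point. Indeed, the Nijenhuis tensor of $I_1$ is a linear function of $d(\omega_2+i\omega_3)$, and $\nabla I_1$ is a linear function of this tensor and $d\omega_1$. The signature plays no role.

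\emph{Holomorphic spheres} \cite[Chapter 3]{McS}. For an embedded holomorphic sphere in a smooth almost complex manifold, the linearized equation induces a Cauchy--Riemann operator on the normal bundle. It is complex linear if the Nijenhuis tensor vanishes along the sphere. If it is surjective, the nearby holomorphic spheres form a smooth family whose tangent space is its kernel. In a complex manifold this family is holomorphic \cite{Ko}.

\emph{Unique continuation} \cite{Ar}. A smooth solution of a second order elliptic system with smooth coefficients and real scalar principal symbol, on a connected manifold, is zero if it vanishes on a nonempty open set. Consider a holomorphic section on one side of a hypersurface, with all structures smooth up to the hypersurface, and suppose that it vanishes there to infinite order. Its extension by zero solves $\db^*\db u=0$ for any smooth extension of the structures. So it vanishes near the hypersurface.

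\end{document}
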